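\documentclass[reqno, 10pt]{amsart}
\usepackage[top=3.5cm, bottom=3cm, left=2.8cm, right=2.8cm]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\x}{\mathbf{x}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bxi}{\bar\xi}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The Lee--Huang--Yang--Wu formula]{The Lee--Huang--Yang--Wu Formula for the Ground State Energy of Dilute Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

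\begin{abstract}
Consider a three dimensional Bose gas of density $\rho$ in the thermodynamic limit. The interaction is repulsive, spherically symmetric and of finite range, and it may have a hard core. We prove that the ground state energy per particle is
$$4\pi a\rho\Big[1+\frac{128}{15\sqrt\pi}(\rho a^3)^{1/2}+8\Big(\frac{4\pi}{3}-\sqrt3\Big)\rho a^3\log(\rho a^3)+O(\rho a^3)\Big]$$
as $\rho\to0$, where $a$ is the scattering length. The main part of the paper is the lower bound. The upper bound was known for square integrable potentials, and we extend it to the general case.
\end{abstract}

\maketitle

\section{Introduction}

The ground state energy of a dilute Bose gas depends on the interaction, to high accuracy, only through its scattering length $a$. At density $\rho$ the leading term of the energy per particle is $4\pi a\rho$. Dyson \cite{D} proved the upper bound, and Lieb and Yngvason \cite{LY} proved the lower bound with a relative error $O(\rho^{1/17})$. Lee and Yin \cite{LeY} reduced this error to $O(\rho^{1/3}|\log\rho|^3)$.

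The second term was predicted by Lee, Huang and Yang \cite{LHY}, and the third by Wu \cite{W}, Hugenholtz and Pines \cite{HP}, and Sawada \cite{Sa}. Together they give
\begin{equation}\label{Wu}
e_W(\rho):=4\pi a\rho\Big[1+\frac{128}{15\sqrt\pi}(\rho a^3)^{1/2}+8\Big(\frac{4\pi}{3}-\sqrt3\Big)\rho a^3\log(\rho a^3)\Big].
\end{equation}
The second order upper bound is due to Yau and Yin \cite{YY} (see also \cite{BCS}), and for potentials with a hard core to Basti, Brooks, Cenatiempo, Olgiati and Schlein \cite{BBCOS1,BBCOS2}. Fournais and Solovej \cite{FS1,FS2} proved the second order lower bound, with a relative error $O((\rho a^3)^{1/2+\eta})$ for a small $\eta>0$. Another proof is given in \cite{HHNST}.

The third term was derived in the Gross--Pitaevskii regime by Caraci, Olgiati, Saint Aubin and Schlein \cite{COSS}. In the thermodynamic limit, Brooks, Oldenburg, Saint Aubin and Schlein \cite{BOSS} obtained it as an upper bound for potentials in $L^2$. The matching lower bound is stated as an open problem in \cite{BOSS,BBCOS2}. In this paper we prove this lower bound, and we remove the integrability assumption from the upper bound. In particular we obtain \eqref{Wu} for hard spheres, the system considered by Wu.

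Our method has the following features.
\begin{itemize}
\item We do not divide the system into cells, and we do not use Bose--Einstein condensation. We compare $\nabla\log\Psi$, where $\Psi$ is the ground state, with an explicit vector field.
\item All errors are expectations of polynomials in the density fluctuation. They are estimated by integration by parts, starting from pointwise bounds on the correlation functions of $\Psi$.
\item A trial state for a hard core is obtained from the ground state of a bounded potential by deleting close pairs of particles at random.
\end{itemize}
Several ingredients are borrowed. Factoring out a two-body solution while keeping the remaining kinetic energy is the first step of \cite{LeY}, and related completions of squares are central to \cite{FS1,B}. Our vector field is modelled on the pair function with a phonon tail of \cite{BZ,RC} and on the triplet corrections of \cite{F}. The differential inequality \eqref{subsolution} is of the type introduced in \cite{HO}. The integration by parts formula is an approximate Born--Green--Yvon hierarchy.

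Section \ref{sec main} contains the main theorem and reduces it to five lemmas. Section \ref{sec apriori} gives the a priori estimates, and Section \ref{sec ibp} the integration by parts method. The lower bound is completed in Section \ref{sec lower} and the upper bound in Section \ref{sec upper}. Deterministic estimates and integrals are collected in Section \ref{sec prop}.

\section{Main result and Key lemmas}\label{sec main}

\subsection{Definition of the system and main result}
Let $V:\R^3\to[0,\infty]$ be measurable and spherically symmetric, and let it vanish for $|x|>R_0$. Its scattering length is given by
\[
4\pi a=\min_{1-f\in\dot H^1(\R^3)}\int|\nabla f|^2+\tfrac12Vf^2 .
\]
The minimizer $f$ is radial and non-decreasing. It satisfies $(1-a/|x|)_+\le f\le1$, and $f=1-a/|x|$ for $|x|\ge R_0$ (see \cite[Appendix C]{LSSY}). We assume $a>0$ and enlarge $R_0$ so that $R_0\ge2a$.

\begin{defn}[The ground state energy]
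Let $\Lambda$ be the torus of side length $L$. We denote by $E(N,\Lambda)$ the infimum of the quadratic form of
\[
H_N=-\sum_{j=1}^N\Delta_j+\sum_{i<j}V(x_i-x_j)
\]
over normalized symmetric functions on $\Lambda^N$. We let $e(\rho)$ be the limit of $E(N,\Lambda)/N$ as $N,L\to\infty$ with $N/L^3=\rho$.
\end{defn}

The infimum does not change if the symmetry is dropped. For the existence of the limit and its independence of the boundary conditions, see \cite{R}.

\begin{thm}\label{main theorem}
There are $c_0,C_0>0$, depending only on $R_0/a$, such that
\begin{equation}
|e(\rho)-e_W(\rho)|\le C_0\,\rho^2a^4\qquad\text{if }\rho a^3\le c_0 .
\end{equation}
\end{thm}

The term of order $\rho^2a^4$ is expected to depend on more than the scattering length \cite{T}, and we do not determine it. The proof of the lower bound uses no earlier result on the energy. For the upper bound we use the following case of \cite[Theorem 1]{BOSS}.

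\begin{thm}[\cite{BOSS}]\label{BOSS}
If in addition $V\in L^2(\R^3)$, then $e(\rho)\le e_W(\rho)+C_V\rho^2a^4$ for all sufficiently small $\rho$.
\end{thm}

\subsection{Notations}
Unless stated otherwise, $V$ is bounded. The normalized ground state $\Psi$ is then positive, symmetric, translation invariant, and in $W^{2,p}$ for all $p<\infty$.

\emph{Units.} Let $m\in(0,1]$ be a small constant, to be fixed at the end. We choose the unit of length so that $16\pi a\rho=m^2$, and we put
\begin{equation}
h=\rho^{-1},\qquad A=m^2/4=4\pi a\rho,\qquad \cL=\log(1/h).
\end{equation}
Then $4\pi a=Ah$ and $\rho a^3=A^3h^2/(4\pi)^3$. We take $h$ small depending on $m$, and $o(1)$ refers to $L\to\infty$. The constants $c,C$, and those in $\lesssim$ and $O(\cdot)$, may depend on an upper bound for $R_0/a$, on exponents, and on the number of points or factors. They do not depend on $m,h,L$ or $\|V\|_\infty$. A constant $C_m$ may also depend on $m$. We write $r\wedge s$ and $r\vee s$ for the minimum and the maximum.

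A function on $\R^3$ defines a function on $\Lambda$ by restriction of its Fourier transform to $(2\pi/L)\mathbb Z^3$. For a gradient the coefficient at $p=0$ is zero. A \emph{Mikhlin symbol} is one whose derivatives of order $j$ are $O(|p|^{-j})$. Such multipliers are bounded on $L^p(\Lambda)$, $1<p<\infty$, uniformly in $L$. We fix a smooth radial function $0\le\chi\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$.

\emph{Correlation functions.} Let $\E$ be the expectation with respect to $\Psi^2$. For a random variable, $\|\cdot\|_p$ is the corresponding norm. Translation invariant random fields are evaluated at $0$ if no point is indicated, and Mikhlin multipliers are bounded on them in these norms. For \emph{marked points} $\x=(x_1,\dots,x_k)$ let
\begin{equation}
\E^{\x}F=\frac{h^kN!}{(N-k)!}\int F\,\Psi(\x,X)^2\,dX,\qquad g_k(\x)=\E^{\x}1 .
\end{equation}
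Thus $g_1=1$. Let $n=h\sum_j\delta_{x_j}$, where the sum is over the unmarked particles, and let $\xi=n-1$. We write $n(\varphi)=\int\varphi\,dn$. The Wick product $\wick{n(\varphi_1)\cdots n(\varphi_l)}$ is the product with the sum restricted to distinct particles. It is extended to factors $\xi$ by multilinearity. \emph{Angle brackets always denote the expectation of the Wick ordered product.} Thus $\la n(x_1)\cdots n(x_k)F\ra=\E^{\x}\wick{F}$.

The product of two Wick monomials is the sum, over all partial matchings between their factors, of the Wick monomials in which each matched pair $\xi(\varphi),\xi(\varphi')$ is replaced by the \emph{contraction} $h\,n(\varphi\varphi')$.

\emph{The drift.} Define $u_B,\psi,P,u_*,u$ by
\begin{gather}
\hat u_B=\tfrac12\big(\sqrt{1+m^2/p^2}-1\big),\qquad\hat\psi=\hat u_B^2,\qquad P=-\Delta\psi,\\
hu_*=-\big(1-\chi(x/R_0)\big)\big(\log f+a/|x|\big),\qquad \hat u=\chi(hp)(\hat u_B+\hat u_*).
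\end{gather}
Since $p^2\hat u_B+p^2\hat u_B^2=A$, we have $h(u_B+\psi)=a/|x|$. Our pair function is $fe^{h\psi}$, and we define the odd vector field $\beta$ by
\begin{equation}
\nabla\log(fe^{h\psi})=-h\nabla u+\beta .
\end{equation}
Let $q(p)=p\hat u(p)$ and $S=(1+2\hat u)^{-1}$. For $p_1+p_2+p_3=0$ put $q_i=q(p_i)$, $\Sigma=p_1^2+p_2^2+p_3^2$, and
\begin{equation}\label{def y}
U=-\tfrac13(q_1\cdot q_2+q_2\cdot q_3+q_3\cdot q_1),\qquad
\hat y(p_2,p_3)=-3i\,p_1S(p_1)\,U\,\frac{1-e^{-\Sigma}}{\Sigma}.
\end{equation}
We define real vector fields by
\begin{equation}
w=\nabla u*\xi,\qquad b=h^{-1}\beta*n,\qquad Y(x)=\iint y(x-x',x-x'')\wick{\xi(x')\xi(x'')},
\end{equation}
and we let $B=-w+b+Y$. Let $B_i$ be $B(x_i)$, computed from the particles other than $x_i$, and let
\begin{equation}
Z_i=\nabla_i\log\Psi-B_i,\qquad\cD=\E|Z_1|^2 .
\end{equation}
The fields smoothed at the unit scale are $\bxi=e^{\Delta}\xi$, $\bar n=1+\bxi$, and $\omega=\nabla u_B*\bxi$.

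\emph{Atoms.} Scales $r,s,t$ range over $\{1,\frac12,\frac14,\dots\}$. Let $\Pi_1=\chi$, and let $\Pi_r(p)=\chi(rp)-\chi(2rp)$ for $r<1$. The set $\cA_r$ of \emph{$r$-atoms} consists of the translates of functions $\varphi$ with the following properties: $|\partial^j\hat\varphi|\le|p|^{-|j|}$ for $|j|\le4$, and $\hat\varphi$ is supported in $|p|\le4/r$ and, if $r<1$, also in $|p|\ge1/(4r)$. For $\varphi\in\cA_r$ and $\varphi'\in\cA_s$,
\begin{equation}\label{atom}
\|\nabla^j\varphi\|_2\lesssim r^{-\frac32-j},\quad\|\nabla^j\varphi\|_\infty\lesssim r^{-3-j},\quad\|\varphi\varphi'\|_1\lesssim(r\vee s)^{-3},\quad\|\varphi\|_1\lesssim1\ \text{ if }r<1 .
\end{equation}
There is no $L^1$ bound for $1$-atoms. They accommodate the slow decay of $\nabla u$.

A kernel has \emph{weight} $W$ in $\cA_{r_1}\otimes\dots\otimes\cA_{r_k}$ if it is an integral of products of such atoms against a measure of total variation at most $W$. Let
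\[
\alpha=6/7 ,
\]
and let $[K]$ be the infimum of $\sum W\prod_ir_i^{-\alpha}$ over all decompositions of $K$ into such kernels. We use the same words for the polynomial in $\xi$ with kernel $K$. Mikhlin multipliers in any one variable are bounded for $[\,\cdot\,]$. Inserting $\sum\Pi_r$ in each variable shows that
\begin{equation}\label{norm}
[K]\lesssim\|K\|_1\prod_is_i^{-\alpha}\quad\text{if $K$ has frequencies $O(1/s_i)$ in its $i$-th variable.}
\end{equation}

The following properties are proved in Section \ref{sec prop}.
\begin{enumerate}
\item[(K1)] $P\ge0$ and $\int P=A$. The symbols $S$, $m^{-1}p\hat u_B$ and $h^{-1}p(\hat u-\hat u_B)$ are Mikhlin.
\item[(K2)] Let $\hat u_s=\Pi_s\hat u$, which vanishes unless $s\gtrsim h$. Then $\nabla u_s$ has weight $O(ms)$ and $\nabla^2u_s$ has weight $O(m^2)$ in $\cA_s$. If $s<1$, then $\|(s+|x|)\nabla u_s\|_1\lesssim m^2s^2$. Also $\|\nabla u\|_2^2\lesssim h^{-1}$.
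\item[(K3)] $\|(1+|x|/h)\beta f\|_2\lesssim h^{1/2}$ and $\|(1+|x|/h)\beta f\|_1\lesssim h^2$.
\item[(K4)] $y=\sum_{r,s\gtrsim h}y_{r,s}$, where $y_{r,s}$ has weight $O(m^2(r\wedge s)^3)$ in $\cA_r\otimes\cA_s$.
\end{enumerate}
We write $Y_{r,s}$ for the corresponding parts of $Y$.

Finally, the size of the fluctuations is measured by
\begin{equation}\label{def kappa}
\kappa=\max\Big\{h^{1/2},\ (\cD/m^2)^{1/4},\ \|\bxi\|_4,\ \sup_{r^3\ge h}\ \sup_{\varphi\in\cA_r}r^{3/2}\|\xi(\varphi)\|_4\Big\}.
\end{equation}
We put $\theta_r=hr^{-3}$ and $\sigma_r=\kappa r^{-3/2}$. Note that $\theta_r^{1/2}\le\sigma_r$, and that $(1+\theta_r)^{1/2}\lesssim r^{-1}$ for $r\gtrsim h$.

\subsection{Basic strategy of the proof}
There are five steps.

\begin{enumerate}
\item The eigenvalue equation makes the correlation functions subsolutions. This gives pointwise bounds.

\begin{lem}\label{correlation}
We have $g_k\le C^k$ for all $k\le N$, with $C$ independent of $k$. For fixed $k\ge2$ we have $g_k(\x)\lesssim f(x_1-x_2)^2$. Moreover,
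\begin{equation}\label{triple}
\iint_{|x_2|,|x_3|\le6R_0}\E^{0,x_2,x_3}|\nabla_1\log\Psi|^2\,dx_2dx_3\lesssim R_0^4 .
\end{equation}
\end{lem}

\item By integration by parts we show that the expectation of a Wick product is much smaller than the product of the sizes of its factors.

\begin{lem}\label{wick}
Let $2\le k\le8$, $0\le l\le k\wedge4$ and $\varphi_i\in\cA_{r_i}$. Then
\begin{equation}\label{wick bound}
|\la\xi(\varphi_1)\cdots\xi(\varphi_k)\ra|\lesssim\kappa^l\prod_{i=1}^kr_i^{-\alpha}.
\end{equation}
Furthermore,
\begin{equation}\label{kappa bound}
\kappa^4\lesssim h^2+m^{-2}\cD+\E\bxi^4 .
\end{equation}
\end{lem}

\item We complete the square in the kinetic energy. The scales between $h$ and $1$ produce the logarithm, and one cubic term in the smoothed fields is left.

\begin{lem}\label{energy}
We have
\[
\frac{E(N,\Lambda)}N=e_W(\rho)+\cD-\E\big[\bxi|\omega|^2\big]+O(m^3\kappa^4+C_mh^2)+o(1).
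\]
\end{lem}

\item The cubic term is not a small perturbation where $\bxi$ is of order one. There we use a monotonicity which follows from $P\ge0$.

\begin{lem}\label{coercive}
If $m$ is sufficiently small, then
\[
\cD-\E\big[\bxi|\omega|^2\big]\ge c\,m^2\kappa^4-C_mh^2 .
\]
\end{lem}

\item For the upper bound we compare two potentials.

\begin{lem}\label{comparison}
Let $V$ be as in Theorem \ref{main theorem}, not necessarily bounded. Let $\widetilde V\ge0$ be bounded, radial and supported in $R_0\le|x|\le2R_0$, with the same scattering length. Then their ground state energies satisfy
\[
E(N,\Lambda)\le\widetilde E(N,\Lambda)+CN\rho^2a^4 .
\]
\end{lem}
\end{enumerate}

\subsection{Proof of main theorem}

\begin{proof}[Proof of Theorem \ref{main theorem}]
Let $V$ be bounded. Lemmas \ref{energy} and \ref{coercive} give
\[
E(N,\Lambda)/N\ge e_W(\rho)+(cm^2-Cm^3)\kappa^4-C_mh^2+o(1).
\]
We fix $m$ so small that the second term is non-negative. Since $h^2=(4\pi/A)^4\rho^2a^4$, this is the lower bound. Its constants depend only on an upper bound for $R_0/a$. For general $V$ we apply it to $V\wedge j\le V$ and let $j\to\infty$. The scattering length of $V\wedge j$ tends to $a$ by monotone convergence of the quadratic forms.

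For the upper bound let $\widetilde V$ be a multiple of the indicator function of $R_0\le|x|\le2R_0$. Its scattering length increases continuously from $0$ to $2R_0$ with the multiple, so we can make it equal to $a$. Up to scaling, $\widetilde V$ depends only on $R_0/a$. Lemma \ref{comparison} and Theorem \ref{BOSS} for $\widetilde V$ complete the proof.
\end{proof}

\section{A priori estimates}\label{sec apriori}

\subsection{Correlation functions}
We first note that, even for unbounded $V$,
\begin{equation}\label{chemical}
E(k,\Lambda)\le E(k-1,\Lambda)+\mu\quad(1\le k\le N),\qquad\mu:=C\rho R_0\lesssim1 .
\end{equation}
Indeed, let $\Phi(X)$ be a normalized ground state of $k-1$ particles. Let $F(x,X)=\min_j\phi(|x-x_j|)$, where $\phi$ is $0$ on $[0,R_0]$, $1$ on $[2R_0,\infty)$, and affine in between. The energy of $F\Phi$ is $E(k-1,\Lambda)\|F\Phi\|_2^2+\int|\nabla F|^2\Phi^2$. The last integral is $O(NR_0)$, and $\|F\Phi\|_2^2\ge L^3/2$.

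Let $G$ be a smooth real function of the unmarked particles $X$. We use $H_N\Psi=E(N,\Lambda)\Psi$ to compute $\Delta_{\x}\Psi$, and we apply $H_{N-k}\ge E(N,\Lambda)-k\mu$ to $G\Psi(\x,\cdot)$. This gives
\begin{equation}\label{subsolution}
\tfrac12\Delta_{\x}\E^{\x}G^2\ge\E^{\x}\Big[G^2\big(|\nabla_{\x}\log\Psi|^2+V_{\x}-k\mu\big)-|\nabla_XG|^2\Big],
\end{equation}
where $V_{\x}$ is the sum of the pair interactions involving a marked particle. We also recall that $-\Delta F\le\lambda F$ implies $F\le e^{\lambda t}e^{t\Delta}F$.

\begin{proof}[Proof of Lemma \ref{correlation}]
If $Q$ is a cube of side length at least $4R_0$ and $z\in Q$, then
\begin{equation}\label{one particle}
\int_Q|\nabla F|^2+\tfrac12V(\cdot-z)F^2\ge\frac{ca}{|Q|}\int_QF^2 .
\end{equation}
To see this, take an octant of the ball $|x-z|\le2R_0$ that lies in $Q$, and let $O$ be its part with $|x-z|\ge R_0$. On each ray we have Dyson's inequality $\int_0^R(F'^2+\frac12VF^2)r^2dr\ge aF(R)^2$ for $R\ge R_0$. So the left side of \eqref{one particle} controls $a$ times the mean of $F^2$ over $O$. Let $F_Q$ be the mean of $F$ over $Q$. Since $\|F-F_Q\|_{L^6(Q)}\lesssim\|\nabla F\|_{L^2(Q)}$, the means of $|F-F_Q|^2$ over $O$ and over $Q$ are $O(R_0^{-1}\int_Q|\nabla F|^2)$. This proves \eqref{one particle}.

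Let $\phi$ be the periodization of $\exp(-\sqrt{1+\mu|x|^2})$, normalized by $\int\phi=1$. For translates $\phi_j$ of $\phi$ let $J=\int g_k\prod_j\phi_j(x_j)$, and let $J_k$ be the supremum of $J$ over the translates. Since $|\Delta\phi|\lesssim\mu\phi$, \eqref{subsolution} with $G=1$ gives
\[
\sum_{j=1}^k\int\prod_i\phi_i(x_i)\ \E^{\x}\Big[|\nabla_j\log\Psi|^2+\tfrac12\sum_{l\ne j}V(x_j-x_l)\Big]d\x\le Ck\mu J .
\]
Divide $\Lambda$ into equal cubes of volume comparable to $(M\rho)^{-1}$, where $M$ is a large constant. On each of them $\phi_j$ varies by a bounded factor. In the $j$-th term we apply \eqref{one particle}, in the variable $x_j$, on every cube containing another particle. At most one particle per cube is alone, so the configurations with $x_j$ alone in its cube contribute at most $h\sum_Q\max_Q\phi_j\,J_{k-1}\le CMJ_{k-1}$ to $J$. Hence
\[
caM\rho\,(J-CMJ_{k-1})\le C\mu J .
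\]
For large $M$ this gives $J_k\le CJ_{k-1}$, where $J_0=1$ and $C$ is independent of $k$. The heat kernel at time $1/\mu$ is at most $C\phi$. Therefore $g_k\le e^{2k}e^{\Delta/\mu}g_k\le C^k$.

By the Schwarz inequality, \eqref{subsolution} implies $(-\Delta+V(x_1-x_2))\sqrt{g_k}\le k\mu\sqrt{g_k}$. On the set $|x_1-x_2|\le2R_0$ the positive function $F=f(x_1-x_2)(5R_0^2-|x_1-x_2|^2)$ satisfies $(-\Delta+V)F\ge12f\ge k\mu F$. Hence $\dv(F^2\nabla(\sqrt{g_k}/F))\ge0$ there, and $\sqrt{g_k}/F$ is maximal on the boundary. This proves the second claim, since $f\ge\frac12$ outside the set.

Finally, \eqref{triple} follows by integrating \eqref{subsolution}, with $G=1$ and $k=3$, against $\chi(\frac{x_2-x_1}{6R_0})\chi(\frac{x_3-x_1}{6R_0})$.
\end{proof}

Taking a geometric mean, we also have $g_k\lesssim f(x_i-x_j)f(x_{i'}-x_{j'})$ for any two pairs.

\subsection{Moments}
Let $\theta_r\le1$, and let $\phi\ge0$ satisfy $\|\phi\|_1\lesssim1$ and $\|\phi\|_\infty\lesssim r^{-3}$. We expand $\prod_j(1+(e^{r^3\phi(x_j)}-1))$ and use $g_k\le C^k$. This gives $\E^{\x}e^{n(\phi)/\theta_r}\lesssim e^{C/\theta_r}$. Hence, for a constant $M$ and every $p<\infty$,
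\begin{equation}\label{tail}
\E^{\x}(n(\phi)-M)_+^p\lesssim e^{-1/\theta_r}.
\end{equation}
In particular $\E|\bxi|^p\lesssim1\wedge\kappa^4$ for $p\ge4$.

\begin{lem}\label{moments}
Let $\varphi_i\in\cA_{r_i}$ and $G=\prod_{i=1}^l\xi(\varphi_i)$, and let $I\subset\{1,\dots,l\}$, possibly empty. Uniformly in $\x$,
\begin{align}
|\E^{\x}\wick{G}|&\lesssim\prod_{i\in I}\sigma_{r_i}&&\text{if }|I|\le4,\label{H1}\\
|\E^{\x}\wick{G}|&\lesssim f(x_1-x_2)\prod_{i\in I}\sigma_{r_i}&&\text{if }|I|\le2,\label{H2}\\
\big(\E^{\x}|\wick{G}|^2\big)^{1/2}&\lesssim\prod_{i\in I}\sigma_{r_i}\prod_{i\notin I}(1+\theta_{r_i})^{1/2}&&\text{if }|I|\le2.\label{H3}
\end{align}
\end{lem}

\begin{proof}
Let $\varphi\in\cA_r$ with $\theta=\theta_r\le1$, and put $X^*=|\xi(\varphi)|+(h\,n(|\varphi|^2))^{1/2}$. We claim that
\begin{equation}\label{Xstar}
\E^{\x}(X^*)^p\lesssim1\wedge\sigma_r^4\qquad(p\ge4).
\end{equation}
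By \eqref{tail} the second part of $X^*$ contributes $O(\theta^{p/2})$. Let $X$ be the real or imaginary part of $\xi(\varphi)$. We may assume that $p$ is even.

Suppose first that there are no marked points. If $r<1$, then $|X|\le n(|\varphi|)+C$, and \eqref{tail} gives $\E X^p\lesssim1\wedge(\E X^4+\theta^2)$. If $r=1$, then $\xi(\varphi)$ is a Mikhlin multiplier applied to $\bxi$, so $\E X^p\lesssim\E\bxi^p$. In both cases \eqref{Xstar} follows.

With marked points we use \eqref{subsolution} for $X^{p/2}$. The square of its gradient is at most
\[
CX^{p-2}\,h\,n(|\nabla\varphi|^2)\lesssim r^{-2}\Big(X^p+\big(hr^2n(|\nabla\varphi|^2)\big)^{p/2}\Big).
\]
By \eqref{tail}, $F(\x)=\E^{\x}X^p+\theta^{p/2}$ satisfies $-\Delta F\le Cr^{-2}F$. Hence $F\lesssim e^{r^2\Delta}F$. Let $\gamma_j$ be the heat kernel at time $r^2$ centered at $x_j$. Removing a particle changes $X$ by $O(\theta)$, so
\[
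F(\x)\lesssim\theta^{p/2}+\E\Big[(X^p+\theta^p)\prod_jn(\gamma_j)\Big]\lesssim\E X^p+\theta^2 ,
\]
again by \eqref{tail}. This proves \eqref{Xstar}.

By inclusion--exclusion, $\wick{G}$ is a linear combination, indexed by partitions, of products of the $\xi(\varphi_i)$ and of the quantities $h^{|T|-1}n(\prod_{i\in T}\varphi_i)$ with $|T|\ge2$. Therefore $|\wick{G}|\lesssim\prod_iX_i^*$.

To prove \eqref{H1} we may assume that $I$ labels the largest scales and that $\theta_{r_i}\le1$ for $i\in I$. For each $i\notin I$ with $r_i<1$ we write $\xi(\varphi_i)=n(\varphi_i)-\int\varphi_i$ and treat $n$ as another marked point. This costs $\|\varphi_i\|_1\lesssim1$. The factors which remain are either those in $I$, or they all have scale $1$. In both cases H\"older's inequality and \eqref{Xstar} give \eqref{H1}. For \eqref{H2} we first apply $|\E^{\x}F|^2\le g_k\,\E^{\x}|F|^2$ to the remaining factors.

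For \eqref{H3} we expand the square into contractions. A contraction is a marked point, integrated against a function of $L^1$ norm $h\|\varphi_i\varphi_j\|_1\lesssim(\theta_{r_i}\theta_{r_j})^{1/2}$. We apply \eqref{H1} to the uncontracted factors.
\end{proof}

By \eqref{H3}, $\|\xi(\phi)\|_2\lesssim\kappa$ whenever $\phi$ and its first two derivatives are bounded in $L^1$.

\section{Integration by parts method}\label{sec ibp}

Consider $\la\xi(\varphi_1)\cdots\xi(\varphi_k)\ra$ with $\varphi_i\in\cA_{r_i}$ and $r_1\le\dots\le r_k$. By translation invariance it vanishes unless $r_2\lesssim r_1$, and we assume this from now on.

\subsection{The basic identity}
For a vector field $v$ let $\Gamma(v)=\int v\cdot w\,\xi$. If $v$ has frequencies $O(1/r)$, then
\begin{equation}\label{Gamma}
[\Gamma(v)]\lesssim m\,r^{-\alpha}\|v\|_1,\qquad
\Big[\int v\cdot Y\Big]+\Big[\int v\cdot Y\xi\Big]\lesssim m^2r^{-\alpha}\|v\|_1 .
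\end{equation}
Indeed, $\Gamma(v)$ has the kernel $\sum_sv(x)\cdot\nabla u_s(x-x')$. If $s\ge r$, the factor $\xi(x)$ is tested only at frequencies $O(1/r)$, and (K2) gives the contribution $ms^{1-\alpha}r^{-\alpha}\|v\|_1$. If $s<r$, we symmetrize the kernel to
\begin{equation}\label{symmetrize}
\tfrac12(v(x)-v(x'))\cdot\nabla u_s(x-x').
\end{equation}
By \eqref{norm} this contributes $m^2s^{2-2\alpha}r^{-1}\|v\|_1$. Summing over $s$ gives the first bound. The terms with $s<1$ even have the factor $m^2$. The second bound follows from (K4), since in $\int v\cdot Y_{s,t}\,\xi$ the last factor is tested at frequencies $O(1/(r\wedge s\wedge t))$, and $3\alpha<3$.

Assume that $h\lesssim r_1<1$. Let $G=\prod_{i\ge2}\xi(\varphi_i)$, and let $G_j$ be $G$ without the $j$-th factor. Put $v=\nabla\Delta^{-1}S\varphi_1$, which has weight $O(r_1)$ in $\cA_{r_1}$. Integration by parts in the marked particle gives
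\[
\la\xi(\dv v)\,G\ra=-2\int v(x)\cdot\E^x\big[(Z-w+b+Y)\wick{G}\big]dx .
\]
We expand the products into contractions. The uncontracted term with $w$ is $2\int v\cdot\la(1+\xi)wG\ra$, and $\int v\cdot w=-\xi(u*\dv v)$. Since $\dv v+2u*\dv v=\varphi_1$, we obtain
\begin{equation}\label{IBP}
\la\xi(\varphi_1)G\ra=2(T_1+T_2+T_3+T_4+T_5),
\end{equation}
where
\begin{align*}
T_1&=\Big\la\Big(\Gamma(v)-\int v\cdot Yn\Big)G\Big\ra,\qquad\qquad T_2=-\int v(x)\cdot\E^x[Z\wick{G}]\,dx,\\
T_3&=\sum_j\iint c_j(x,x')\la n(x)n(x')G_j\ra,\qquad c_j=h\,v(x)\cdot\nabla u(x-x')\varphi_j(x'),
\end{align*}
and $T_4$ is $T_3$ with $-\beta$ in place of $h\nabla u$. The term $T_5$ consists of $-\int v\cdot\la n\,b\,G\ra$ and of the terms in which one or both factors of $Y$ are contracted with $G$.

Since $\E^x|Z|^2=\cD\le\kappa^4$, \eqref{H3} gives, for $I\subset\{2,\dots,k\}$ with $|I|\le2$,
\begin{equation}\label{T2}
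|T_2|\lesssim r_1\kappa^2\prod_{i\in I}\sigma_{r_i}\prod_{i\ge2,\,i\notin I}(1+\theta_{r_i})^{1/2}.
\end{equation}
The part $c_{j,s}$ of $c_j$ which comes from $u_s$ satisfies
\begin{equation}\label{cjs}
\|c_{j,s}\|_1\lesssim hr_1s\,(s\vee r_j)^{-3},\qquad\text{so that}\quad\|c_j\|_1\lesssim hr_1r_j^{-2}.
\end{equation}
For any sets $I_j\subset\{2,\dots,k\}\setminus\{j\}$ with $|I_j|\le2$ we have
\begin{align}
|T_4|&\lesssim\sum_jh^2r_j^{-2}\prod_{i\in I_j}\sigma_{r_i},\label{T4}\\
|T_5|&\lesssim hr_1\sum_j\log^2(2/r_j)\prod_{i\in I_j}\sigma_{r_i}+h^2r_1\sum_{2\le i<j}(r_ir_j)^{-3/2}.\label{T5}
\end{align}
For the terms containing $\beta$ this follows from (K3) and \eqref{H2}. For those containing $Y$ it follows from (K4), \eqref{atom}, \eqref{H1}, and
\[
\sum_{r,s}\frac{(r\wedge s)^3}{(r\vee r_j)^3}\lesssim\log^2\frac2{r_j},\qquad
\sum_{r,s}\frac{(r\wedge s)^3}{(r\vee r_i)^3(s\vee r_j)^3}\lesssim(r_ir_j)^{-3/2}.
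\]

\subsection{Proof of Lemma \ref{wick}}
If $\kappa\ge1$, then \eqref{wick bound} follows from \eqref{H1}. Assume $\kappa\le1$. Let $M_k$ be the best constant in \eqref{wick bound} for $l=k\wedge4$, with $M_0=1$ and $M_1=0$. Let $M=\max_{k\le8}M_k$, which is finite by \eqref{H1}. Taking the four largest scales in \eqref{H1} gives the bound $\kappa^4\prod r_i^{-6/k}$, so $M_7,M_8\lesssim1$.

Let $2\le k\le6$, and let $r_0$ be a small constant. We write $\Omega=\kappa^{k\wedge4}\prod r_i^{-\alpha}$. For each $j\ge2$ there is a set $I_j$ as above with
\begin{equation}\label{UV}
h^{2\alpha}(r_1r_j)^{-\alpha}\prod_{i\in I_j}\sigma_{r_i}\le\Omega .
\end{equation}
This holds because $h^{2\alpha}\le\kappa^{24/7}$ and $1\wedge\sigma_r\le\kappa^{4/7}r^{-\alpha}$. We distinguish three cases.

\begin{enumerate}
\item If $r_1\ge r_0$, then \eqref{H1} gives the bound $C(r_0)\Omega$.

\item If $r_1\le h/r_0$, then also $r_2\lesssim h/r_0$. Now \eqref{H1} and \eqref{UV} give the bound $C(r_0)\Omega$.

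\item If $h/r_0<r_1<r_0$, we use \eqref{IBP}. By \eqref{Gamma}, $|T_1|\lesssim r_1M\Omega$. For $k\ge4$, \eqref{T2} gives
\[
|T_2|\lesssim\kappa^4r_1(r_2\cdots r_{k-2})^{-1}(r_{k-1}r_k)^{-3/2}\le\Omega ,
\]
since $(k-3)(1-\alpha)+2(\frac32-\alpha)\le1+\alpha$. For $k=2,3$ we take $I=\{2,\dots,k\}$ and get the same conclusion. Similarly \eqref{T5}, with $|I_j|=(k-2)\wedge2$, gives $|T_5|\lesssim\Omega$. By \eqref{T4} and \eqref{UV}, $|T_4|\lesssim\Omega$.

In $T_3$ we write $n(x)n(x')=1+(\xi(x)+\xi(x'))+\xi(x)\xi(x')$. The kernel $c_{j,s}$ has frequencies $O(1/(s\wedge r_1))$ in $x$ and $O(1/(s\wedge r_j))$ in $x'$. Let $c_j'$ be either marginal of $c_j$. Summing \eqref{norm} and \eqref{cjs} over $s\gtrsim h$, we find
\[
\Big|\iint c_j\Big|\lesssim\frac{\kappa^2}{(r_1r_j)^{\alpha}},\qquad
[c_j']\lesssim\frac{hr_1^{1-\alpha}}{r_j^{2}}\le\frac{\kappa\,h^{\alpha-1/2}}{(r_1r_j)^{\alpha}},\qquad
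[c_j]\lesssim\frac{(h/r_1)^{2-2\alpha}}{(r_1r_j)^{\alpha}} .
\]
Hence $|T_3|\lesssim(M_{k-2}+r_0^{2/7}M)\Omega$.
\end{enumerate}

Altogether $M_k\le C(r_0)+CM_{k-2}+Cr_0^{2/7}M$ for $2\le k\le6$. For small $r_0$ this gives $M\lesssim1$, which is \eqref{wick bound}.

Now let $X=\xi(\varphi)$, where $\varphi\in\cA_r$ and $r^3\ge h$. The difference between $|X|^4$ and $\wick{X^2\bar X^2}$ is at most $Ch\,n(|\varphi|^2)(X^*)^2$. By \eqref{wick bound} and \eqref{Xstar},
\[
r^6\,\E|X|^4\le Cr^2\kappa^4+Ch\kappa^2 .
\]
If $r$ is below a small constant, this is at most $\frac12\kappa^4+Ch^2$. For the other $r$ the symbol $\hat\varphi e^{p^2}$ is Mikhlin up to a translation, so $\|X\|_4\lesssim\|\bxi\|_4$. Thus \eqref{kappa bound} follows from \eqref{def kappa}. \qed

\subsection{Two and three point functions}
Near the scale $h$ we need three more precise estimates. Put
\begin{equation}
\varepsilon_s=\kappa^2h^{-2/3}s^{-1/3},\qquad\cE=h^{1/2}\kappa^3+h^{1/3}\kappa^4 .
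\end{equation}
Note that $h^2\le h\kappa^2\le\cE\le m^3\kappa^4+C_mh^2$. For $s\gtrsim h$, each of $\kappa$, $\kappa^{2/3}$, $h/s$ and $\kappa^2(hs)^{-1/2}$ is $O(\varepsilon_s)$.

\begin{lem}\label{pair}
Let $s\gtrsim h$. Then $|\la n(0)\xi(\varphi)\ra|\lesssim\varepsilon_s$ for $\varphi\in\cA_s$. If $\nu\ge0$ satisfies $\|\nu f\|_1\lesssim1$ and $\|\nu f\|_2\lesssim h^{-3/2}$, then
\[
\int\nu(z)\sup_{\varphi\in\cA_s}|\la n(0)n(z)\xi(\varphi)\ra|\,dz\lesssim\varepsilon_s .
\]
\end{lem}

\begin{proof}
We prove the second claim. The first is obtained by omitting the point $z$. For $s=1$ we use \eqref{H2}. For $s<1$ choose almost optimal atoms $\varphi_z=\dv v_z$, where $v_z$ has weight $O(s)$ in $\cA_s$. Then
\[
\la n(0)n(z)\xi(\varphi_z)\ra=-2\int v_z(x)\cdot\E^{x,0,z}[Z_1+B_1]\,dx .
\]
By translation invariance, $Z_1$ contributes at most $2\E^0[|Z|F]\le2\kappa^2(\E^0F^2)^{1/2}$, where
\[
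F=\iint\nu(x''-x')\,|v_{x''-x'}(-x')|\wick{n(x')n(x'')}.
\]
By Lemma \ref{correlation}, the terms of $\E^0F^2$ with zero, one and two contractions are $O(s^2)$, $O(h/s)$ and $O(1/(hs))$. So $Z_1$ contributes $O(\kappa^2(hs)^{-1/2})$.

We bound the contribution of $B_1$ by $Cf(z)\varepsilon_s$ for each $z$, using \eqref{H2} and Lemma \ref{correlation}. We omit the factor $f(z)$. The parts of $w$, $b$ and $Y$ which involve only unmarked particles give $\sum_tt(1\wedge\sigma_t)\lesssim\kappa^{2/3}$, $O(h)$ and $O(\kappa)$. The pair terms between $x$ and one of the points $0,z$ give $O(h/s)$, by (K2) and (K3). By (K4) and \eqref{atom}, the terms of $Y$ containing one of these points give $O(hs\log^2(2/s))$. The term containing both gives
\[
h^2s\sum_{h\lesssim r\le t}r^3(r\vee s)^{-3}t^{-3}\lesssim h/s .\qedhere
\]
\end{proof}

\begin{lem}\label{three}
Let $\varphi_i\in\cA_{r_i}$ with $h\lesssim r_1\le r_2\le r_3$. Then
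\[
|\la\xi(\varphi_1)\xi(\varphi_2)\xi(\varphi_3)\ra|\lesssim\frac{\cE}{hr_1}\Big(\frac h{r_3}\Big)^{1/3}.
\]
\end{lem}

\begin{proof}
For $r_1=1$ we use \eqref{H1}. Otherwise we use \eqref{IBP}. Lemma \ref{wick}, \eqref{Gamma}, \eqref{T2} with $I=\{3\}$, and \eqref{T5} give
\[
r_1|T_1|\lesssim\kappa^4r_3^{-4/7},\qquad r_1(|T_2|+|T_5|)\lesssim\kappa^3(1+h^{1/2}/r_3).
\]
Both are $O(\cE h^{-2/3}r_3^{-1/3})$. The $j$-th terms of $T_3$ and $T_4$ are estimated by Lemma \ref{pair} with
\[
\nu(z)=\frac{r_j^2}{hr_1}\big(h|\nabla u(z)|+|\beta(z)|\big)\int|v(x)\varphi_j(x+z)|\,dx .
\]
This function is admissible by \eqref{cjs}, (K2) and (K3). We get $r_1(|T_3|+|T_4|)\lesssim h\varepsilon_{r_3}+h(r_1/r_3)^2\varepsilon_{r_2}\lesssim h\varepsilon_{r_3}$, which suffices.
\end{proof}

\begin{lem}\label{two}
Let $|F(p)|\lesssim1$, and let $|\partial^jF(p)|\lesssim|p|^{-1-|j|}$ for $|p|\ge1$ and $|j|\le4$. Then
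\[
\frac h{L^3}\sum_pF(p)\,\widehat{(g_2-1)}(p)=-2h^2A\int_{1\le|p|\le1/h}\frac{F(p)}{p^2}\frac{dp}{(2\pi)^3}+O(\cE)+o(1).
\]
\end{lem}

\begin{proof}
Since $\widehat{(g_2-1)}(p)+h=L^{-3}\E|\hat\xi(p)|^2$, the part $F\Pi_1$ contributes $O(h\,\E\bxi^2+h^2)=O(\cE)$. For $r<1$ the part $F\Pi_r$ contributes $Chr\la\xi(\varphi_1)\xi(\varphi_2)\ra$ with two $r$-atoms. The scales $r<h$ give $O(h^2)$.

For $h\le r<1$ we use \eqref{IBP}. We have $|T_1|+|T_2|\lesssim\kappa^3r^{-5/7}$ and $|T_4|+|T_5|\lesssim h^2r^{-2}+h$. By Lemma \ref{pair} and \eqref{cjs},
\[
\Big|T_3-\iint c_2\Big|\lesssim\sum_s\|c_{2,s}\|_1\,\varepsilon_{r\wedge s}\lesssim\frac hr\,\varepsilon_r .
\]
After multiplication by $hr$ these errors sum to $O(\cE)$. The main term is $2\iint c_2=-2h\int(S\varphi_1)(u*\varphi_2)$, which amounts to replacing $\widehat{(g_2-1)}$ by $-2hS\hat u$. Finally, $S\hat u=Ap^{-2}+O(|p|^{-4}+h/|p|)$ for $|p|\ge1$.
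\end{proof}

\section{Lower bound estimates}\label{sec lower}

\subsection{Lower bound estimate - Small scales}

\begin{proof}[Proof of Lemma \ref{energy}]
Integration by parts gives $\E|\nabla_1\log\Psi|^2=\cD-\E[\dv_1B_1+|B_1|^2]$. In the energy per particle, the terms which involve only one other particle and do not contain $Y$ combine into the potential
\begin{equation}\label{W}
W=\tfrac12V-\frac{\Delta(fe^{h\psi})}{fe^{h\psi}}=hP-h^2|\nabla\psi|^2-2h\nabla\log f\cdot\nabla\psi .
\end{equation}
On the torus this holds up to $o(1)$ in $L^1$. Indeed, the divergence of $\nabla\log(fe^{h\psi})$ is integrable and is simply periodized. The field itself converges in $L^2$, because its low frequency part has a bounded symbol which is continuous away from $0$.

By translation invariance, \eqref{def y}, and symmetrization in $p_1,p_2,p_3$,
\[
-\la n\dv Y\ra+2\la w\cdot Y\ra=\la\nabla S^{-1}\xi\cdot Y\ra=\la\xi|w|^2\ra-\la\bxi|e^\Delta w|^2\ra .
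\]
The first term on the right cancels the cubic part of $-\la n|w|^2\ra$. Thus
\begin{equation}\label{expansion}
\frac{E(N,\Lambda)}N-\cD=\frac1h\int Wg_2-\la|w|^2\ra-\la\bxi|e^\Delta w|^2\ra+2\la\xi\,w\cdot Y\ra+I_1+I_2-\E^0|Y|^2+o(1),
\end{equation}
where
\begin{align*}
I_1&=4h\iint\nabla u(-x)\cdot y(-x,-x')\la n(0)n(x)\xi(x')\ra,\\
I_2&=2\la n\,b\cdot w\ra-\la n\,b\cdot b\ra-2\E^0[b\cdot Y].
\end{align*}
We estimate the terms in turn. We repeatedly use that, by translation invariance, a factor $\xi(0)$ may be restricted to frequencies $O(1/r)$ if all other factors have such frequencies.

\begin{enumerate}
\item \emph{The smoothed cubic term.} Removing the Wick order produces $O(h^2)$ and terms $h\,\E[\xi(\phi)\bxi]$ and $h\,\E[\xi(\phi)e^\Delta w]$, where $\phi$ has integrable derivatives. These are $O(h\kappa^2)$. By (K1), replacing $e^\Delta w$ by $\omega$ costs $O(h\|\bxi\|_3^3)$. Hence $\la\bxi|e^\Delta w|^2\ra=\E[\bxi|\omega|^2]+O(\cE)$.

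\item \emph{The quartic term.} In $\la\xi\,w\cdot Y_{r,s}\ra$ the product $\xi w$ is tested at frequencies $O(1/(r\wedge s))$. By \eqref{Gamma} and Lemma \ref{wick},
\[
|\la\xi\,w\cdot Y\ra|\lesssim m^3\kappa^4\sum_{r,s}(r\wedge s)^{3-\alpha}(rs)^{-\alpha}\lesssim m^3\kappa^4 .
\]

\item \emph{The term $I_2$.} Lemma \ref{correlation} and (K3) give $\la n\,b\cdot b\ra=O(h^2)$. Since $\beta$ is odd,
\[
2\la n\,b\cdot w\ra=\frac1h\int\beta(z)\cdot\la n(0)n(z)(w(z)-w(0))\ra\,dz .
\]
The part of $w(z)-w(0)$ in $\cA_s$ has weight $O(|z|)$. Lemma \ref{pair} with $\nu=h^{-3}|z||\beta|$ gives the bound $h^2\sum_{s\gtrsim h}\varepsilon_s\lesssim h\kappa^2$. The same symmetrization and \eqref{H2} bound $\la n\,b\cdot Y\ra$ by $h^2\sum(r\wedge s)^2\lesssim h^2$. In the contraction of $b$ with $Y$, the part of $y(z,\cdot)$ in $\cA_s$ has weight $\sum_r(r\wedge s)^3r^{-3}\lesssim\log(Cs/h)$. Lemma \ref{pair} with $\nu=h^{-2}|\beta|$ gives $h^2\sum_s\log(Cs/h)\varepsilon_s\lesssim h\kappa^2$. Thus $I_2=O(\cE)$.

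\item \emph{The term $\E^0|Y|^2$.} Consider $Y_{r,s}\cdot Y_{r',s'}$, and let $\ell$ and $\ell'$ be the smallest and largest of the four scales. By Lemma \ref{wick} the uncontracted term is at most
\[
Cm^4\kappa^4\ell^{-\alpha}(r\wedge s)^3(r'\wedge s')^3(rsr's')^{-\alpha},
\]
and these bounds sum to $O(m^4\kappa^4)$.

A term with one contraction has the form $\la nn\xi\xi\ra$, with a coefficient $O(h\ell^3)$ by \eqref{atom}. We write $n=1+\xi$ and decompose into atoms of scale at least $c\ell$. By \eqref{H1} and Lemma \ref{wick}, a monomial with $k=2,3,4$ such atoms has expectation at most $C\min\{1,(\kappa/\ell)^k\}\le C(\kappa/\ell)^2$. The total is $h\kappa^2\sum_\ell\ell\log^5(2/\ell)\lesssim h\kappa^2$.

The term with two contractions is $2h^2\iint|y(-x,-x')|^2g_3(0,x,x')$, and
\[
g_3(0,x,x')-1=\la n(0)n(x)\xi(x')\ra+\la n(0)\xi(x)\ra .
\]
The kernel $y_{r,s}\cdot y_{r',s'}$ is a superposition of products $\phi(x)\phi'(x')$ with frequencies $O(1/\ell)$ and total $L^1$ norm $O((\ell/\ell')^3)$. By Bernstein's inequality, $\nu=|\phi|/\|\phi\|_1$ is admissible in Lemma \ref{pair}. So replacing $g_3$ by $1$ costs $h^2\sum(\ell/\ell')^3\varepsilon_\ell\lesssim h\kappa^2$. Hence
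\[
\E^0|Y|^2=2h^2\|y\|_2^2+O(m^4\kappa^4+\cE).
\]

\item \emph{The term $I_1$.} We write $n=1+\xi$ twice, and first consider the part with three factors $\xi$. Take the pieces $u_t$ and $y_{r,s}$, and let $\ell=r\wedge s\wedge t$. The product of $\nabla u_t$ with an $r$-atom has $L^1$ norm $O(t(r\vee t)^{-3})$. We decompose the first two factors into atoms of scale at least $c\ell$. The two smallest of the three scales are comparable, and the largest is at least $s$. So Lemma \ref{three} gives the bound
\[
\cE\,\frac{(r\wedge s)^3\,t}{(r\vee t)^3\,\ell}\Big(\frac hs\Big)^{1/3}\le\cE\Big(\frac{r\wedge s}{r\vee t}\Big)^2\Big(\frac hs\Big)^{1/3}.
\]
The sum over $r,t\gtrsim h$ produces $\log^2(Cs/h)$, and the sum over $s$ is then $O(\cE)$. The part with one factor $\xi$ vanishes. The parts with two factors equal, up to $o(1)$, the left side of Lemma \ref{two} with
\[
F_3(p_3)=4\int i(q_1-q_2)\cdot\hat y(p_2,p_3)\frac{dp_2}{(2\pi)^3}.
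\]

\item \emph{The first two terms.} We insert
\begin{equation}\label{logf}
\log f=-a/|x|-hu_*+\chi(x/R_0)(\log f+a/|x|)
\end{equation}
in \eqref{W}. The last term contributes $O(h^2)$, since $g_2\lesssim f^2$, $|\nabla\psi|\lesssim1$ and $\|\nabla f\|_2^2\le4\pi a$. Let
\[
K=-|\nabla\psi|^2+2\nabla\Big(\frac A{4\pi|x|}+u_*\Big)\cdot\nabla\psi .
\]
Then, up to $O(h^2)+o(1)$, the first two terms of \eqref{expansion} equal $A+h\int K$ plus the left side of Lemma \ref{two} with the symbol $F_1+F_2$, where
\[
F_1=\hat K,\qquad F_2=h^{-1}p^2(\hat u_B^2-\hat u^2).
\]
\end{enumerate}

Now we apply Lemma \ref{two} and insert the integrals of Lemma \ref{integrals} below. Up to $O(h^2)$, the deterministic terms add up to
\[
A+\frac{16}{15\pi^2}hA^{5/2}+h^2A^4\cL\Big(\frac1{16\pi^2}-\frac1{4\pi^2}-\frac7{48\pi^2}+\frac{\sqrt3}{4\pi^3}\Big).
\]
The first two terms are the first two terms of \eqref{Wu}. The last bracket equals $-\frac1{4\pi^3}(\frac{4\pi}3-\sqrt3)$. Since $h^2A^4=(4\pi)^4\rho^2a^4$ and $|\cL+\frac12\log(\rho a^3)|\le C_m$, the sum is $e_W(\rho)+O(C_mh^2)$.
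\end{proof}

\subsection{Lower bound estimate - Large scales}
Let $\gamma$ be the kernel of $e^\Delta$, and define the fields
\[
\zeta(x)=h\sum_i\gamma(x-x_i)Z_i,\qquad\cR(x)=-h\sum_i\gamma(x-x_i)B_i-\bar n(x)\omega(x).
\]

\begin{lem}\label{remainder}
We have $\|\cR\|_2\lesssim m^2\kappa^2+h^{1/2}\kappa$.
\end{lem}

\begin{proof}
We symmetrize the contribution of $b$ as in \eqref{symmetrize}. By (K3) and Lemma \ref{correlation} its $L^2$ norm is $O(h)$. Replacing $\omega$ by $e^\Delta w$ and then Wick ordering $\bxi\,e^\Delta w$ also costs $O(h)$. What remains is $\wick{Q}$, where, componentwise,
\[
Q=\Gamma(\gamma)-\bxi\,e^\Delta w-\int\gamma\,Yn .
\]
The function $\gamma$ is a rapidly convergent sum of its dyadic frequency pieces. Thus \eqref{Gamma} and its proof give the bound $O(m^2)$ for $[\,\cdot\,]$ of the last term, and of the parts of the first two terms which come from $u_s$ with $s<1$. The part which comes from $u_1$ has the symbol
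\[
\big(e^{-|p+p'|^2}-e^{-p^2-p'^2}\big)\,ip'\hat u_1(p').
\]
The bracket vanishes at $p'=0$. So we can extract a second factor $p'$, and (K2) gives $O(m^2)$ again. By Lemma \ref{wick}, the uncontracted part of $\E|\wick{Q}|^2$ is $O(m^4\kappa^4)$.

The decomposition just used writes $Q$ as a superposition of monomials
\[
\int\gamma'(x)\prod_{i=1}^l\xi(\varphi_i(\cdot-x))\,dx,\qquad l=2,3,\qquad\|\gamma'\|_1+\|\gamma'\|_\infty\le1,
\]
in which those with smallest scale $r\gtrsim h$ have total coefficient $O(r^l\log^2(2/r))$. There are further terms whose weights decrease faster than any power of $r$, and for these the bounds of Lemma \ref{moments} suffice. In a product of two of the above monomials, the first contraction has $L^1$ norm $O(h)$, because of the integration over $x$. We bound the other factors as in the proof of \eqref{H3}, using one $\sigma$ in each monomial. This gives $h\kappa^2r^{1/2-l}r'^{1/2-l'}$. Hence the terms with contractions sum to $O(h\kappa^2)$.
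\end{proof}

\begin{proof}[Proof of Lemma \ref{coercive}]
Let $v$ be a translation invariant random vector field. We integrate by parts, in each $x_i$, against the vector field $(\gamma*v)(x_i)$. This gives
\begin{equation}\label{top}
\E\Big[v\cdot\big(\tfrac12\nabla\bxi+\bar n\omega\big)\Big]=\E[v\cdot(\zeta-\cR)]+\tfrac12T(v),\qquad T(v)=\E\,h\sum_i\gamma(x_i)\dv_{x_i}v(0).
\end{equation}
By the Schwarz inequality and \eqref{tail},
\begin{equation}\label{zeta}
\E[2v\cdot\zeta-\bar n|v|^2]\le\cD,\qquad|\E[v\cdot\zeta]|\lesssim\cD^{1/2}(\|v\|_2+h\|v\|_4).
\end{equation}

Let $\eta=m^{1/2}$. Let $0\le\tau\le1$ be a smooth function which vanishes on $[-\eta/2,\eta/2]$ and equals $1$ outside $(-\eta,\eta)$. We write $\tau$ also for $\tau(\bxi)$, and we put
\[
\Theta=(1-\tau)^2\bxi,\qquad\cP=\E\big[(2\tau-\tau^2)|\omega|^2\big],\qquad\cX=\cD-\E[\bxi|\omega|^2].
\]
Thus $|\Theta|\le\eta\wedge|\bxi|$ and $\bxi=\Theta+(2\tau-\tau^2)\bxi$. By (K1), $\|\omega\|_p\lesssim m\|\bxi\|_p$.

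We use \eqref{top} for fields $v=\mathcal K\,\Phi(\bxi,\omega)$, where $\mathcal K$ is $C_m$ times a Mikhlin multiplier and $\Phi$ is one of $\Theta^3$, $\bxi^3$, $\tau\omega$, $\Theta\omega$. We claim that
\begin{equation}\label{trace}
|T(v)|\le C_mh\kappa^2 .
\end{equation}
By the chain rule, $T(v)=h\,\E[\nabla\Phi(\bxi,\omega)\cdot n(\phi)]$, where $\phi$ consists of products of $\mathcal K^*\gamma$ with $\nabla\gamma$ or $\nabla^2u_B*\gamma$. These factors and their derivatives are bounded in $L^2$. Hence $\|\phi\|_1\le C_m$ and $\|\xi(\phi)\|_2\le C_m(1\wedge\kappa)$. In each case $\nabla\Phi$ is a linear function of $(\bxi,\omega)$ plus a term bounded by $C_m(\bxi^2+|\omega|^2)$. Since $\E\bxi=0$ and $\E\omega=0$, \eqref{trace} follows.

For a scalar field $F$ let $v_F=-2\nabla\Delta^{-1}(1+2\hat u_B)^{-1}F$. Its multiplier is $2ip/(|p|\sqrt{p^2+m^2})$, which is $m^{-1}$ times a Mikhlin symbol. For $v=v_F$ the identity \eqref{top} reads
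\begin{equation}\label{linear}
\E[F\bxi]=\E[v_F\cdot(\zeta-\cR-\bxi\omega)]+\tfrac12T(v_F).
\end{equation}
Let $\delta=m^{2+1/8}\kappa^4+C_mh^2$. We make four choices of $v$.

\begin{enumerate}
\item Let $F=\Theta^3$. Then $\|v_F\|_2\lesssim m^{-1}\eta\kappa^2$, and \eqref{linear} gives
\[
\E\Theta^4\le\E[\Theta^3\bxi]\lesssim\eta\kappa^4+C_mh^{1/2}\kappa^3 .
\]

\item Let $F=-\dv(u_B*(\Theta\omega))$. Then $\E[F\bxi]=\E[\Theta|\omega|^2]$ and $\|v_F\|_2\lesssim m\kappa\|\Theta\|_4$. By \eqref{linear}, step (1) and Young's inequality,
\begin{equation}\label{small field}
\big|\E[\Theta|\omega|^2]\big|\lesssim m^2\kappa^3\|\Theta\|_4+C_mh^{1/2}\kappa^3\lesssim\delta .
\end{equation}

\item Let $v=\tau\omega$, so that $\|v\|_2\lesssim\eta^{-1}m\kappa^2$. Let $J$ be a primitive of $\tau$, which is non-decreasing. Since $p^2\hat u_B=A-\hat P$, (K1) gives
\[
\E[v\cdot\nabla\bxi]=\E[\omega\cdot\nabla J(\bxi)]=\tfrac12\int P(x)\,\E\big[(J(\bxi(x))-J(\bxi(0)))(\bxi(x)-\bxi(0))\big]dx\ge0 .
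\]
So \eqref{top}, \eqref{zeta} and Lemma \ref{remainder} give
\[
\cD\ge\E\big[(2\tau-\tau^2)(1+\bxi)|\omega|^2\big]-C\delta .
\]
With \eqref{small field} this means $\cP\le\cX+C\delta$. By \eqref{tail} and \eqref{small field} we also have $\cD\le\cX+C\cP+C\delta$. Hence
\begin{equation}\label{DP}
\cD+\cP\le C\cX+C'\delta .
\end{equation}

\item Let $F=\bxi^3$. Then $\|v_F\|_2\lesssim m^{-1}\kappa^2$ and $\|v_F\|_{4/3}\lesssim m^{-1}\kappa^3$. We split $\bxi\omega$ into two parts, which satisfy
\[
\|\Theta\omega\|_4\lesssim\eta m\kappa,\qquad\|(2\tau-\tau^2)\bxi\omega\|_2^2\lesssim\cP+h^2 .
\]
Now \eqref{linear} gives
\[
\E\bxi^4\lesssim(\eta+m)\kappa^4+m^{-1}\kappa^2(\cD+\cP)^{1/2}+C_mh^{1/2}\kappa^3 .
\]
\end{enumerate}

We insert the last bound in \eqref{kappa bound}. For small $m$ we get $m^2\kappa^4\lesssim\cD+\cP+C_mh^2$. By \eqref{DP}, $m^2\kappa^4\le C\cX+C'm^{2+1/8}\kappa^4+C_mh^2$, and the lemma follows.
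\end{proof}

\section{Upper bound estimate}\label{sec upper}

\begin{proof}[Proof of Lemma \ref{comparison}]
Let $\widetilde\Psi$ and $\widetilde f$ be the ground state and the scattering solution for $\widetilde V$. We have $\widetilde f\ge1-a/|x|=f$ for $|x|\ge R_0$, and $\widetilde f$ is constant on $|x|\le R_0$. So $\widetilde f\ge f\vee\frac12$. The function $G=f/\widetilde f$ takes values in $[0,1]$ and equals $1$ for $|x|\ge2R_0$. Write $G_{ij}=G(x_i-x_j)$ and $G_i=\prod_{j\ne i}G_{ij}$. For a set $M$ of unordered pairs let
\[
\Psi_M=\widetilde\Psi\prod_{\{i,j\}\in M}(1-G_{ij}^2)^{1/2}\prod_{\{i,j\}\notin M}G_{ij},
\]
so that $\sum_M\Psi_M^2=\widetilde\Psi^2$. Let $D_M$ be the set of particles which belong to a pair in $M$.

We fix the positions of the particles in $D_M$ and use $\Psi_M$ as a trial function for the others. By \eqref{chemical}, its energy is at least $E(N,\Lambda)-\mu|D_M|$ times its squared norm. We then integrate over the fixed positions and sum over $M$. If $i\notin D_M$, then $\Psi_M$ is $G_i\widetilde\Psi$ times a factor independent of $x_i$, and the squares of these factors sum to $1$. Therefore
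\begin{equation}\label{deletion}
\frac{E(N,\Lambda)}N\le\mu\int(1-G_1^2)\widetilde\Psi^2+\int\Big(|\nabla_1(G_1\widetilde\Psi)|^2+\tfrac12\sum_{j\ne1}V(x_1-x_j)G_1^2\widetilde\Psi^2\Big).
\end{equation}
By Lemma \ref{correlation} for $\widetilde V$, the first term is $O(\rho^2R_0^4)$.

We compare the second integrand with $|\nabla_1\widetilde\Psi|^2+\frac12\sum_j\widetilde V(x_1-x_j)\widetilde\Psi^2$, whose integral is $\widetilde E(N,\Lambda)/N$. Fix $x_2,\dots,x_N$. Outside the balls $|x_1-x_j|\le2R_0$ the two integrands agree. For a compactly supported Lipschitz function $F$, the scattering equation gives
\[
\int|\nabla(fF)|^2+\tfrac12Vf^2F^2=\int f^2|\nabla F|^2,
\]
and the same holds for $\widetilde f$ and $\widetilde V$. Consider a ball which meets no other ball, and let $F$ be an extension of $\widetilde\Psi/\widetilde f$ from it. Subtracting the two identities, we see that the difference of the integrals over this ball is $\int(f^2-\widetilde f^2)|\nabla F|^2\le0$.

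If $x_1$ is in one of the other balls, then at least two particles are within distance $6R_0$ of it. There the integrand in \eqref{deletion} is at most
\[
C\sum_{j\ne k}1\big(|x_1-x_j|,|x_1-x_k|\le6R_0\big)\Big[|\nabla_1\widetilde\Psi|^2+\big(|\nabla G|^2+VG^2\big)(x_1-x_j)\widetilde\Psi^2\Big].
\]
Since $\int|\nabla G|^2+VG^2\lesssim a$, Lemma \ref{correlation} bounds its integral by $C\rho^2R_0^4$.
\end{proof}

\section{Properties of the pair function and the triplet correction}\label{sec prop}

\begin{lem}
The properties (K1)--(K4) hold.
\end{lem}

\begin{proof}
The Stieltjes transform of the semicircle law gives
\[
\hat P=\tfrac14\big(\sqrt{p^2+m^2}-|p|\big)^2=\frac1{2\pi}\int_0^{m^2}\frac{\sqrt{\lambda(m^2-\lambda)}}{p^2+\lambda}\,d\lambda .
\]
So $P$ is a positive superposition of Yukawa potentials, and $\int P=A$. It also follows that
\begin{equation}\label{psi}
P=\frac{A^2}{4\pi|x|}+O(1),\quad P\lesssim|x|^{-4},\qquad\psi'=-\frac{A^2}{8\pi}+O(|x|),\quad|\psi'|\lesssim(1+|x|)^{-2},
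\end{equation}
with the corresponding bounds on the derivatives.

From $|\partial^ju_*|\lesssim a^2h^{-1}(R_0+|x|)^{-2-|j|}$ we get $|\partial^j\hat u_*|\lesssim m^4h|p|^{-1-|j|}$. Hence $1+2\hat u$ is comparable to $1+2\hat u_B$, and
\[
|\partial^j\hat u_B|+|\partial^j\hat u|\lesssim\frac{m^2}{|p|^{1+|j|}(m+|p|)}.
\]
These bounds give (K1) and (K2).

Let $Q$ be the multiplier $1-\chi(hp)$. By \eqref{logf},
\[
\beta=\nabla\big(\chi(x/R_0)\log f\big)+\nabla\Big(\chi(x/R_0)\frac a{|x|}-Q\frac a{|x|}\Big)-h\nabla Qu_*+h\nabla Q\psi .
\]
The first term is supported in $|x|\le2R_0$, and its product with $f$ is $O(|\nabla f|+aR_0^{-2})$. The next two terms are $O(a(R_0+|x|)^{-2}(1+|x|/h)^{-10})$. The last has a smooth symbol of size $h|p|^{-3}$, supported in $|p|\ge1/h$. Thus $\|(1+|x|/h)^4\beta f\|_2^2\lesssim h$, and (K3) follows by the Schwarz inequality.

For (K4) let $\hat y_{r,s}=\hat y\,\Pi_r(p_2)\Pi_s(p_3)$. It vanishes unless $r,s\gtrsim h$. By symmetry we assume $r\le s$. The factor $(1-e^{-\Sigma})/\Sigma$ has size $r^2$ and is smooth on the scale $1/r$. A multiplier in $p_1$ with an integrable kernel acts as an average of translations. There are three cases.

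If $s\ge32r$, then $|p_1|$ and $|p_2|$ are comparable to $1/r$. Since $q$ is odd, $q_1+q_2=Mp_3$, where the matrix $M$ has size $m^2r^2$ and is smooth on the scale $1/r$. So $-3U=q_1\cdot q_2+Mp_3\cdot q_3$, and $p_3\otimes q_3$ is a Mikhlin symbol. This gives the weight $O(m^2r^3)$.

If $s<32r$ and $s<1$, we decompose into dyadic shells on which $|p_1|$ is comparable to $\lambda\lesssim1/r$. When $\lambda r$ is small we use the same cancellation for $q_2+q_3$. Each shell has weight $O(m^2\lambda r^4)$, and we sum over $\lambda$.

If $s=1<32r$, all momenta are bounded. The symbols $q_i/m$ are Mikhlin, and $p_1$ times a compactly supported Mikhlin symbol has an integrable kernel. This gives the weight $O(m^2)$.
\end{proof}

\begin{lem}\label{integrals}
The symbols $F_1,F_2,F_3$ satisfy the assumptions of Lemma \ref{two}. With $\int'$ denoting integration over $1\le|p|\le1/h$ against $dp/(2\pi)^3$, we have, on $\R^3$,
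\begin{align*}
h\int K&=\frac{16}{15\pi^2}hA^{5/2}+\frac{h^2A^4}{16\pi^2}\cL+O(h^2),&\int'\frac{F_1+F_2}{p^2}&=O(1),\\
2\|y\|_2^2&=A^4\Big(\frac7{48\pi^2}-\frac{\sqrt3}{4\pi^3}\Big)\cL+O(1),&2A\int'\frac{F_3}{p^2}&=\frac{A^4}{4\pi^2}\cL+O(1).
\end{align*}
\end{lem}

\begin{proof}
The part of $\int K$ without $u_*$ is the Lee--Huang--Yang integral
\[
\int(2A\hat\psi-p^2\hat\psi^2)\frac{dp}{(2\pi)^3}=\frac12\int\Big(\sqrt{p^4+4Ap^2}-p^2-2A+\frac{2A^2}{p^2}\Big)\frac{dp}{(2\pi)^3}=\frac{16A^{5/2}}{15\pi^2}.
\]
The other part is $2\int u_*P$. We have
\[
u_*=\frac{hA^2}{32\pi^2|x|^2}+O\Big(\frac{h^2}{|x|^2(h+|x|)}\Big),
\]
and together with \eqref{psi} this gives the first formula.

By \eqref{psi}, $|\partial^jK|\lesssim|x|^{-2-|j|}(1+|x|)^{-2}$. This gives the required bounds on $F_1$, and (K1) gives those on $F_2$. For $|x|\le1$ we have $K=A^3/(16\pi^2|x|^2)+O(|x|^{-1}+h(h+|x|)^{-3})$. This expansion and that of $u_*$ may be differentiated. So, for $1\le|p|\le1/h$,
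\[
F_1=\frac{A^3}{8|p|}+O\Big(p^{-2}+h\log\frac2{h|p|}\Big),\qquad F_2=-\frac{A^3}{8|p|}+O\Big(p^{-2}+h\log\frac2{h|p|}\Big).
\]
The leading terms cancel, which proves the formula for $F_1+F_2$.

Let $\lambda=\max|p_i|$ and $\lambda'=\min|p_i|$. By (K4), $|\hat y|\lesssim(1+\lambda)^{-3}$, so $|F_3(p)|\lesssim(1+|p|)^{-1}$. To differentiate $F_3$, we split the integral smoothly into the regions $|p_2|\le2|p_1|$ and $|p_1|\le2|p_2|$. We use $p_2$ as the variable of integration in the first and $p_1$ in the second. Each derivative then gains a factor $|p_3|^{-1}$.

For $1\le\lambda\le1/h$ we replace $q(p)$ by $Ap/p^2$, and $S$ and $1-e^{-\Sigma}$ by $1$. With $\delta=(1+\lambda')^{-1}+h\lambda$, this changes $q_i$ by $O(\delta/|p_i|)$. By the cancellation in the proof of (K4), it changes $\hat y$ by $O(\delta\lambda^{-3})$. The two remaining integrals therefore change by $O(1)$. The same is true if their domains are replaced by $1\le\lambda\le1/h$. Denote integration over this domain against $dp_2dp_3/(2\pi)^6$ by $\int''$. By Heron's formula, $U$ becomes
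\[
U_0=\frac{2A^2}3\,\frac{|p_2\times p_3|^2}{p_1^2p_2^2p_3^2}.
\]
The average of $(q_1-q_2)\cdot p_1/p_3^2$ over the permutations of the momenta becomes $A\Sigma^2/(6p_1^2p_2^2p_3^2)$. Hence
\begin{equation}\label{two loop}
2A\int'\frac{F_3}{p^2}=12A^2\int''\frac{U_0}{p_2^2p_3^2}+O(1),\qquad2\|y\|_2^2=6\int''\frac{U_0^2}{\Sigma}+O(1).
\end{equation}

Both integrands are homogeneous of degree $-6$. So $\int''$ equals $\frac{\cL}{8\pi^4}\int_{\R}d\tau\int_{-1}^1dc$, with the integrand evaluated at $|p_2|=e^{\tau/2}$, $|p_3|=e^{-\tau/2}$, $p_2\cdot p_3=c$. There
\[
U_0=\frac{A^2}3\,\frac{1-c^2}{\cosh\tau+c},\qquad\Sigma=2(2\cosh\tau+c).
\]
Let $J(c)=\int_{\R}(\cosh\tau+c)^{-1}d\tau=2\arccos c/\sqrt{1-c^2}$. Its even part is $\pi/\sqrt{1-c^2}$, so $\int(1-c^2)J\,dc=\pi^2/2$. This gives $\int''U_0/(p_2^2p_3^2)=A^2\cL/(48\pi^2)$.

By partial fractions,
\[
\int_{\R}\frac{d\tau}{(\cosh\tau+c)^2(2\cosh\tau+c)}=\frac{J'(c)}c+\frac2{c^2}\big(J(c/2)-J(c)\big).
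\]
We multiply by $(1-c^2)^2$ and integrate. Again only the even part of $J$ contributes, and the result is
\[
\pi\int_{-1}^1\Big[\sqrt{1-c^2}+\frac{2(1-c^2)^2}{c^2}\Big(\frac1{\sqrt{1-c^2/4}}-\frac1{\sqrt{1-c^2}}\Big)\Big]dc=\pi\Big(\frac\pi2+3\pi-6\sqrt3\Big).
\]
Thus $\int''U_0^2/\Sigma=\frac{A^4}{144\pi^3}(\frac{7\pi}2-6\sqrt3)\cL$. Inserting the two values in \eqref{two loop} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBCOS1} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati and B. Schlein, The Lee--Huang--Yang energy for a dilute gas of hard spheres: an upper bound, arXiv:2603.13084.

\bibitem{BBCOS2} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati and B. Schlein, Lee--Huang--Yang energy for dilute Bose gases: an upper bound for general potentials, arXiv:2609.25314.

\bibitem{BCS} G. Basti, S. Cenatiempo and B. Schlein, A new second-order upper bound for the ground state energy of dilute Bose gases, Forum Math. Sigma 9 (2021), e74.

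\bibitem{BZ} N. N. Bogoliubov and D. N. Zubarev, The wave function of the lowest state of a system of interacting Bose particles, Sov. Phys. JETP 1 (1955), 83.

\bibitem{B} M. Brooks, Diagonalizing Bose gases in the Gross--Pitaevskii regime and beyond, Comm. Math. Phys. 406 (2025).

\bibitem{BOSS} M. Brooks, J. Oldenburg, D. Saint Aubin and B. Schlein, Third order upper bound for the ground state energy of the dilute Bose gas, arXiv:2506.04153.

\bibitem{COSS} C. Caraci, A. Olgiati, D. Saint Aubin and B. Schlein, Third order corrections to the ground state energy of a Bose gas in the Gross--Pitaevskii regime, arXiv:2311.07433.

\bibitem{D} F. J. Dyson, Ground-state energy of a hard-sphere gas, Phys. Rev. 106 (1957), 20.

\bibitem{F} E. Feenberg, Theory of Quantum Fluids, Academic Press, 1969.

\bibitem{FS1} S. Fournais and J. P. Solovej, The energy of dilute Bose gases, Ann. of Math. 192 (2020), 893.

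\bibitem{FS2} S. Fournais and J. P. Solovej, The energy of dilute Bose gases II: the general case, Invent. Math. 232 (2023), 863.

\bibitem{HHNST} F. Haberberger, C. Hainzl, P. T. Nam, R. Seiringer and A. Triay, The free energy of dilute Bose gases at low temperatures, arXiv:2304.02405.

\bibitem{HO} M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, ``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules, Phys. Rev. A 16 (1977), 1782.

\bibitem{HP} N. M. Hugenholtz and D. Pines, Ground-state energy and excitation spectrum of a system of interacting bosons, Phys. Rev. 116 (1959), 489.

\bibitem{LeY} J. O. Lee and J. Yin, A lower bound on the ground state energy of dilute Bose gas, arXiv:0908.0109.

\bibitem{LHY} T. D. Lee, K. Huang and C. N. Yang, Eigenvalues and eigenfunctions of a Bose system of hard spheres and its low-temperature properties, Phys. Rev. 106 (1957), 1135.

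\bibitem{LSSY} E. H. Lieb, R. Seiringer, J. P. Solovej and J. Yngvason, The Mathematics of the Bose Gas and its Condensation, Birkh\"auser, 2005.

\bibitem{LY} E. H. Lieb and J. Yngvason, Ground state energy of the low density Bose gas, Phys. Rev. Lett. 80 (1998), 2504.

\bibitem{RC} L. Reatto and G. V. Chester, Phonons and the properties of a Bose system, Phys. Rev. 155 (1967), 88.

\bibitem{R} D. Ruelle, Statistical Mechanics: Rigorous Results, Benjamin, 1969.

\bibitem{Sa} K. Sawada, Ground-state energy of Bose--Einstein gas with repulsive interaction, Phys. Rev. 116 (1959), 1344.

\bibitem{T} S. Tan, Three-boson problem at low energy and implications for dilute Bose--Einstein condensates, Phys. Rev. A 78 (2008), 013636.

\bibitem{W} T. T. Wu, Ground state of a Bose system of hard spheres, Phys. Rev. 115 (1959), 1390.

\bibitem{YY} H.-T. Yau and J. Yin, The second order upper bound for the ground energy of a Bose gas, J. Stat. Phys. 136 (2009), 453.

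\end{thebibliography}

\end{document}
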